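\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Li}{{\rm Li}}
\newcommand{\Log}{{\rm Log}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lms}{\longmapsto}

\begin{document}

\title{The freeness and depth conjectures\\ for variations of Hodge-Tate structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
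\maketitle
\tableofcontents

\begin{abstract}
Goncharov conjectured that the motivic Lie coalgebra of a field becomes cofree once its weight one part is removed, that classical polylogarithms cogenerate it, and that the depth of a multiple polylogarithm can be read off from its cobracket.

We prove the Hodge-theoretic form of these statements for variations of mixed Hodge-Tate structures on a polydisc, in all weights, depths and dimensions. The Lie coalgebra of variations is cofree modulo weight one. An element is killed by the $d$-th iterate of the truncated cobracket only if it is a limit of combinations of multiple polylogarithms of depth at most $d$. Here the real periods of the element and of all its iterated cobrackets converge locally uniformly. The limit cannot be replaced by a finite sum.

We also prove the conjecture of Goncharov and Zhu which identifies mixed Tate Breuil-Kisin-Fargues modules with comodules over an explicit Hopf algebra.
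\end{abstract}

\section{Introduction and main results}

\subsection{Summary}

\paragraph{Two conjectures on the motivic Lie coalgebra.}
Mixed Tate motives over a field $F$ should be the comodules over a graded Lie coalgebra with weight one part $F^*\otimes\Q$. Goncharov made two predictions about the quotient by this part. The {\it freeness conjecture} \cite{G95} says that the quotient is cofree, with the classical polylogarithms as cogenerators. This is where the polylogarithmic motivic complexes come from. The {\it depth conjecture} \cite[Conjecture 7.6]{G01} says that a combination of multiple polylogarithms has depth at most $d$ exactly when its $d$-th iterated cobracket vanishes in the quotient. See \cite{CMRR} for a recent account.

Goncharov and Zhu \cite{GZ} described the Hopf algebra which receives the Hodge realization in families, that of variations of Hodge-Tate structures. We show that it has the structure predicted by the two conjectures.

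\paragraph{The Lie coalgebra of variations.}
Fix a bounded open polydisc $U\subset\C^m$ centered at $0$. Write $\cO$ and $\Omega^i$ for the holomorphic functions and $i$-forms on $U$. Variations of mixed $\Q$-Hodge-Tate structures on $U$ form a mixed Tate category. Let $\cH$ be its Hopf algebra, and $(\cL,\delta)$ the Lie coalgebra of indecomposables of $\cH$. The weight one part is
$$
V:=\cL_1=\cO^*\otimes\Q=\cO/2\pi i\,\Q .
$$
The quotient $\overline\cL:=\cL/\cL_1=\bigoplus_{n\geq2}\cL_n$ carries the {\it truncated cobracket} $\overline\delta$. Let $\cC_d\subset\overline\cL$ be the kernel of its $d$-th iterate $\overline\delta^{[d]}$, and put $\cB:=\cC_1={\rm Ker}\,\overline\delta$.

\begin{theorem}\label{TA}
The Lie coalgebra $\overline\cL$ is cofree. For every $n\geq 2$ the complex
\begin{equation}\label{Gamma}
\cB_n\lra\cB_{n-1}\otimes V\lra\cB_{n-2}\otimes\Lambda^2V\lra\ldots\lra\cB_2\otimes\Lambda^{n-2}V\lra\Lambda^nV,
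\end{equation}
placed in degrees $[1,n]$, computes the Deligne cohomology $H^*_{\rm D}(U,\Q(n))$.
\end{theorem}

For $m\geq2$ the Lie coalgebra $\cL$ itself has cohomological dimension $m$, since $H^n_{\rm D}(U,\Q(n))$ is the space of closed $n$-forms when $n\geq2$.

\paragraph{Multiple polylogarithms and real periods.}
Take $z_1,\ldots,z_k\in\cO$ with $0<|z_i|<1$. The multiple polylogarithm $\Li_{n_1,\ldots,n_k}(z_1,\ldots,z_k)$ is a period of a framed variation on $U$ \cite{G01}. We use the same symbol for its class in $\cL$. Let $\cD_d\subset\overline\cL$ be the $\Q$-span of these classes with $k\leq d$.

Each $x\in U$ gives a {\it real period} $p_j(x):\cL_j\to\R$, recalled in Section \ref{S3}. On $\Li_j(z)$ it is a multiple of the single-valued $j$-logarithm of $z(x)$. Linear functionals on $\cL$ form a Lie algebra, with the bracket dual to $\delta$. So an element $w\in\cL_n$ and a composition ${\bf j}=(j_1,\ldots,j_k)$ of $n$ determine a function on $U^k$:
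$$
\Pi_{\bf j}(w)(x_1,\ldots,x_k):=\bigl\langle[p_{j_1}(x_1),[p_{j_2}(x_2),\ldots,p_{j_k}(x_k)]\ldots],\,w\bigr\rangle .
$$
For $k=1$ this is the single-valued function attached to $w$. For $k=n$ it is the symbol of $w$, with every letter $a$ replaced by a multiple of $\log|a|$ in its own variable.

\begin{definition}
The {\rm period topology} on $\cL_n$ is the topology of locally uniform convergence of all the functions $\Pi_{\bf j}$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{TB}
For all $n\geq2$ and $d\geq1$, the space $\cD_d\cap\cL_n$ is a dense subspace of $\cC_d\cap\cL_n$ in the period topology. In particular, the classical polylogarithms $\Li_n(z)$ span a dense subspace of the term $\cB_n$ of the complex (\ref{Gamma}).
\end{theorem}

It is deduced from an algebraic statement, Theorem \ref{TD}. Consider the Lie algebra generated by the Taylor coefficients of the real periods. Its part of weight at least two is free, and the lower central series of this part is exactly the annihilator of the depth filtration.

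\paragraph{The $p$-adic period morphism.}
Let $R=\bigoplus_nR_n$, where $R_n={\rm B}_{\rm crys}^{\varphi=p^n}$. Goncharov and Zhu attach to $R$ a graded Hopf algebra with components
$$
{\cal A}^\varphi_n(R)=(R_1/\Q_pt)\otimes_{\Q_p}R_1^{\otimes(n-1)},\qquad n\geq1,
$$
where $t$ is Fontaine's element. The next statement is conjectured in \cite[Section 5.2]{GZ}. It is independent of Theorems \ref{TA} and \ref{TB}, and follows quickly from Fargues' classification.

\begin{theorem}\label{TC}
The Hopf algebra of the category of mixed Tate Breuil-Kisin-Fargues modules is canonically isomorphic to ${\cal A}^\varphi_\bullet(R)$. The isomorphism is compatible with the period morphism for crystalline mixed Tate Galois representations.
\end{theorem}

\paragraph{What is not proved.}
We do not prove Goncharov's conjectures for a field. They ask for finite identities with algebraic arguments, while Theorem \ref{TB} gives limits. Also, the period topology is not Hausdorff, as it sees only the real Hodge structures. For the algebraic conjecture the theorem has the following meaning. No linear obstruction to it can be built continuously from real periods, symbols and their derivatives on a polydisc.

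\subsection{Examples and earlier work}

\paragraph{Example: the weight 2.}
Here $\cB_2=\cL_2$, and (\ref{Gamma}) is an analog of the Bloch complex. Let $U$ be a disc with coordinate $x$. Then $H^2_{\rm D}(U,\Q(2))=0$, so there is $w\in\cB_2$ with $\delta w=e^x\wedge e^{x^2}$, in multiplicative notation. Consider the map $a\wedge b\mapsto da/a\wedge db/b$ to the K\"ahler $2$-forms over $\C$ of the field of meromorphic functions. It kills $\delta\Li_2(z)$ for every $z$. It does not kill $\delta w$, because $e^x$ and $e^{x^2}$ are algebraically independent. Thus $w\notin\cD_1$, and ``dense'' cannot be replaced by ``equal'' in Theorem \ref{TB}.

\paragraph{Example: the weight 5.}
The truncated cobracket is a map $\cL_5\to\cL_2\otimes\cL_3$. Theorem \ref{TA} says that it is onto. Theorem \ref{TB} says that each element of its kernel is a limit of combinations of $\Li_5(z)$. This applies to every algebraic combination of multiple polylogarithms which satisfies Goncharov's criterion, near any of its regular points.

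\paragraph{Earlier work.}
The algebraic depth conjecture is known in weight four \cite{Ga}, \cite{GR}, in weight six and depth three \cite{MR}, \cite{Ch}, and when the depth exceeds half the weight \cite{Ru}. Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} proved its surjectivity half over quadratically closed fields, and reduced the rest to depth one. We use their argument in Lemma \ref{Ldepth}. The new point here is depth one in arbitrary weight. The relation of $\cH$ to Deligne cohomology is the subject of \cite{G15} and \cite{GZ}.

The proof of Theorem \ref{TA} combines the logarithm sheaf of \cite{BL} with a Koszul argument of the kind used by Green \cite{Gr} and Nori \cite{No}. The module studied in Section \ref{S4} is an infinitesimal Alexander invariant in the sense of \cite{PSu}. We control its torsion by the method of the acyclicity lemma of Peskine and Szpiro \cite{PSz}.

\paragraph{The structure of the paper.}
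Section \ref{S2} proves Theorem \ref{TA}. Section \ref{S3} introduces the Lie algebra of real periods. Section \ref{S4} contains the key step, which determines all polynomial identities satisfied by a function and its powers. Section \ref{S5} proves Theorem \ref{TB}, and Section \ref{S6} proves Theorem \ref{TC}.

\section{The freeness theorem}\label{S2}

\subsection{The absolute Hodge complex}

A variation on $U$ is a finite-dimensional $\Q$-vector space $M$ with a finite increasing filtration $W_\bullet$, indexed by even integers, and a decreasing filtration $F^\bullet$ of $M_\cO:=M\otimes_\Q\cO$ by submodules, such that
$$
M_\cO=F^p\oplus W_{2p-2}M_\cO,\qquad dF^p\subset F^{p-1}\otimes_\cO\Omega^1 .
$$
There is a functorial decomposition
\begin{equation}\label{split}
M_\cO=\bigoplus_pF^p\cap W_{2p}M_\cO,\qquad F^p\cap W_{2p}M_\cO\cong\gr^W_{2p}M\otimes\cO .
\end{equation}
We also allow filtered unions of variations. These are the graded $\cH$-comodules. Consider the following complex, which starts in degree $0$:
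$$
K(M):\quad W_0M\lra W_0M_\cO/F^0\stackrel{d}{\lra}(W_0M_\cO/F^{-1})\otimes_\cO\Omega^1\stackrel{d}{\lra}(W_0M_\cO/F^{-2})\otimes_\cO\Omega^2\lra\ldots
$$
By (\ref{split}) the functor $K$ is exact. Clearly $H^0K(M)=\Hom(\Q(0),M)$. For $n\geq1$, the complex $K(\Q(n))$ is $\Q(n)\to\cO\to\ldots\to\Omega^{n-1}$. It computes $H^*_{\rm D}(U,\Q(n))$, since $U$ is Stein and contractible.

\begin{lemma}\label{Leff}
Every class in $H^1K(M)$ is killed by an embedding $M\subset M'$.
\end{lemma}

\begin{proof}
Represent the class by $s\in W_0M_\cO$ with $ds\in F^{-1}\otimes\Omega^1$. Let $M'=M\oplus\Q v$, with $v$ of weight zero. For $p\leq0$ enlarge $F^p$ by $\cO\cdot(v-s)$. This is a variation, and $s\equiv v$ modulo $F^0$.
\end{proof}

\subsection{The logarithm variation}

Put $\tau=2\pi i$. Let $E$ be the $\Q$-vector space $\cO$, with
$$
W_{-4}E=0,\quad W_{-2}E=\Q\tau,\quad W_0E=E,\qquad F^1=0,\quad F^0={\rm Ker}(\cO\otimes_\Q\cO\to\cO),\quad F^{-1}=E_\cO .
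$$
It is the universal Kummer extension $0\to\Q(1)\to E\to V\otimes\Q(0)\to0$. Set
$$
\Log:=\varinjlim_N\,(S^NE)(-N),
$$
where the transition maps multiply by $\tau$. Then $W_0(\Log(n))$ equals $S^nE$ for $n\geq0$, and vanishes for $n<0$.

\begin{proposition}\label{Pvan}
One has $H^iK(\Log(n))=0$ for all $i\geq2$ and all $n$.
\end{proposition}

\begin{proof}
In $E_\cO$ consider the elements $e=\tau\otimes\tau^{-1}$ and $[f]=f\otimes1-e\cdot f$, for $f\in\cO$. The latter depends only on the class of $f$ in $V$. We have $F^0E_\cO=V\otimes\cO$, and
$$
de=0,\qquad d[f]=-e\,df .
$$
Therefore $S^nE_\cO=\bigoplus_{j=0}^ne^{n-j}\,S^jV\otimes\cO$, and the term of $K(\Log(n))$ in degree $i+1\geq1$ is
$$
\bigoplus_{j<n-i}S^jV\otimes_\Q\Omega^i .
$$
Filter these terms by $q=i+j$. The exterior derivative on $\Omega^i$ raises $q$, and the rest of the differential preserves it. So the graded pieces are, up to sign, the full complexes
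\begin{equation}\label{Kos}
S^qV\otimes\cO\lra S^{q-1}V\otimes\Omega^1\lra\ldots\lra\Omega^q,\qquad0\leq q<n,
\end{equation}
with the $\cO$-linear differential $v_1\cdots v_j\otimes\omega\mapsto\sum_av_1\cdots\widehat v_a\cdots v_j\otimes dv_a\wedge\omega$.

The map $V\otimes_\Q\cO\to\Omega^1$, $v\otimes f\mapsto f\,dv$, is split by the coordinate functions. Let $N$ be its kernel. Then the direct sum of the complexes (\ref{Kos}) over all $q\geq0$ is
$$
S_\cO(N)\otimes_\cO\bigl(S_\cO(\Omega^1)\otimes_\cO\Lambda^\bullet_\cO(\Omega^1)\bigr).
$$
The second factor is the de Rham complex of a polynomial ring over $\cO$, so it is $\cO$-linearly homotopy equivalent to $\cO$. Hence (\ref{Kos}) has cohomology only at its first term, which sits in degree $1$ of $K$.
\end{proof}

\subsection{Proof of Theorem \ref{TA}}

A variation $M$ embeds into $M\otimes\Log$, which is an iterated extension of twists of $\Log$. By Lemma \ref{Leff} and Proposition \ref{Pvan}, the functors $H^iK$ with $i>0$ vanish on injective objects. Therefore
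\begin{equation}\label{Ext}
H^iK(M)=\Ext^i(\Q(0),M).
\end{equation}

Let ${\rm G}={\rm Spec}\,\cH$. It maps onto the vector group ${\rm Spec}\,S(V)$. The kernel ${\rm I}$ has Lie coalgebra $\overline\cL$. The comodule $E(-1)$ is isomorphic to $\cH_0\oplus\cH_1$, since both are universal extensions of $V\otimes\Q(-1)$ by $\Q(0)$. So $\Log$ is the subcomodule $S(V)\subset\cH$ of functions on ${\rm G}/{\rm I}$. Shapiro's lemma and (\ref{Ext}) give
$$
H^i(\overline\cL)_n=H^i({\rm I},\Q)_n=\Ext^i(\Q(0),\Log(n))=0\qquad\mbox{for }i\geq2 .
$$
A positively graded Lie coalgebra with vanishing $H^2$ is cofree.

The identity $\delta^2=0$ implies $\delta\cB_n\subset\cB_{n-1}\otimes V$ for $n\geq3$. So (\ref{Gamma}) is a subcomplex of the weight $n$ part of the cochain complex $\Lambda^\bullet\cL$. Filter both by the number of factors from $V$. The graded pieces of $\Lambda^\bullet\cL$ are $\Lambda^\bullet\overline\cL\otimes\Lambda^pV$, with cohomology $(\Q\oplus\cB)\otimes\Lambda^pV$. Thus the inclusion is a quasi-isomorphism. Finally $H^i(\cL)_n=\Ext^i(\Q(0),\Q(n))=H^i_{\rm D}(U,\Q(n))$ by (\ref{Ext}). \qed

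\section{The Lie algebra of real periods}\label{S3}

\paragraph{The real period operator.}
We regard ${\rm G}$ as the group of unipotent tensor automorphisms of the functor $\gr^W$. For $x\in U$, the decomposition (\ref{split}) gives an isomorphism $a_x:\gr^WM\otimes\C\to M\otimes\C$, functorial and compatible with tensor products. Both sides have real structures. So $b_x:=\overline a_x^{\,-1}a_x$ is an element of ${\rm G}(\C)$, and $\overline b_x=b_x^{-1}$. The real periods are defined by
$$
\log b_x=i\sum_{j\geq1}p_j(x),\qquad p_j(x)\in\Hom_\Q(\cL_j,\R).
$$
Write $p_j:=p_j(0)$. The value of $p_1$ on a unit $z$ is a fixed non-zero multiple of $\log|z(0)|$. By \cite[Section 1]{BD}, $p_j(\Li_j(z))$ is a fixed non-zero multiple of the real part (for $j$ odd) or the imaginary part (for $j$ even) of
\begin{equation}\label{sv}
\sum_{r=0}^{j-1}\frac{2^rB_r}{r!}\,\log^r|c|\;\Li_{j-r}(c),\qquad c=z(0).
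\end{equation}
Here $B_r$ are the Bernoulli numbers, and $B_0=1$.

\paragraph{The Lie algebra $\g$.}
From now until Section \ref{S6}, tensor operations on complex vector spaces are over $\C$. Let $P$ be the space of polynomials on $\C^m$ vanishing at $0$. Its graded dual $P^\vee$ is spanned by the Taylor coefficients of positive order. These are functionals on $V=\cO/2\pi i\,\Q$. Their complex conjugates span a space $\overline P{}^\vee$.

\begin{definition}
Let $\g=\bigoplus_n\g_n$ be the complex Lie subalgebra of $\bigoplus_n\Hom_\Q(\cL_n,\C)$ generated by $p_2,p_3,\ldots$ and by the weight one space
$$
X:=\C p_1\oplus P^\vee\oplus\overline P{}^\vee .
$$
Set $\g':=\bigoplus_{n\geq2}\g_n$.
\end{definition}

Let $Z^i$ be the space of closed polynomial $i$-forms, and $Z_i$ its graded dual. We identify $Z^1$ with $P$ by means of $d$. The transpose of $f\wedge g\mapsto df\wedge dg$ is a map $Z_2\to\Lambda^2P^\vee$. Denote its image by $J$.

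\begin{lemma}\label{Lper}
i) The bracket $\Lambda^2X\to\g_2$ kills $J$ and its conjugate $\overline J$.

ii) The functional $p_j(x)$ is a power series in $x,\overline x$ with coefficients in $\g_j$. On each $w\in\cL_j$ this series converges absolutely and locally uniformly on $U$.
\end{lemma}

\begin{proof}
Put $h(x)=a_0^{-1}a_x\in{\rm G}(\C)$. It is holomorphic in $x$, and $h(0)=1$. By Griffiths transversality the form $\omega=h^{-1}dh$ sends $\gr^W_{2p}$ to $\gr^W_{2p-2}$. So it is a functional on $\cL_1$ with values in $\Omega^1$. Evaluating it on $E$ shows that it is a non-zero multiple of $f\mapsto df$. In particular $d\omega=0$. The Maurer-Cartan equation then gives $[\omega,\omega]=0$. The Taylor coefficients of this identity and their conjugates give i).

The Taylor coefficients of $\omega$ lie in $P^\vee$. Hence those of $\log h$ lie in the Lie algebra generated by $P^\vee$. Now $b_x=\overline{h(x)}^{\,-1}b_0\,h(x)$, and the Campbell-Hausdorff formula shows that the coefficients of $\log b_x$ lie in $\g$. Treating $x$ and $\overline x$ as independent variables, we see that $p_j(x)(w)$ extends holomorphically to the polydisc $U\times U$. This gives the convergence.
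\end{proof}

\section{Identities satisfied by a function and its powers}\label{S4}

Let $A=S(P^\vee)$ be the ring of polynomials in the Taylor coefficients of $f\in P$. An element $\Phi\in A\otimes P^\vee$ is a function $\Phi(f;g)$ on $P\times P$, polynomial in $f$ and linear in $g$. For any vector space $Y$ we have the Koszul differential
$$
\partial:S(Y)\otimes\Lambda^2Y\lra S(Y)\otimes Y,\qquad q\otimes a\wedge b\lms qa\otimes b-qb\otimes a .
$$
The elements of $\partial(A\otimes J)$ are the functions $\langle\Psi(f),df\wedge dg\rangle$ with $\Psi\in A\otimes Z_2$. They vanish when $g$ is a polynomial in $f$. The converse is the key to Theorem \ref{TB}.

\begin{proposition}\label{Pkey}
Let $\Phi\in A\otimes P^\vee$ satisfy $\Phi(f;f^k)=0$ for all $f\in P$ and all $k\geq1$. Then $\Phi\in\partial(A\otimes J)$.
\end{proposition}

\begin{proof}
We may assume $m\geq1$. Let ${\bf f}\in A[[x_1,\ldots,x_m]]$ be the universal power series without constant term. Let $a_j\in A$ be its coefficient of $x_j$. For a $\C$-algebra $B$, the continuous dual of the module of closed formal $i$-forms over $B$ is $B\otimes Z_i$. Exterior multiplication by $d{\bf f}$ preserves closed forms. Transposing it, we get a complex of free $A$-modules
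$$
C_\bullet:\quad0\lra A\otimes Z_m\lra\ldots\lra A\otimes Z_2\lra A\otimes Z_1\lra0 .
$$
Write $H_i$ for its homology at $A\otimes Z_i$. We must show that the class of $\Phi$ in $H_1$ is zero.

{\it Step 1: the complex away from the critical locus.}
Consider first the complex $Z^1\to\ldots\to Z^m$ with the differential $dx_j\wedge$. A closed $i$-form killed by it is $dx_j\wedge\eta$, where $\eta$ does not involve $dx_j$ and is closed in the remaining variables. If $i\geq2$, the Poincar\'e lemma in those variables gives $dx_j\wedge\eta=dx_j\wedge d\zeta$. So this complex is exact except at $Z^1$, where the kernel has the basis $d(x_j^k)$, $k\geq1$.

Over $B=A[a_j^{-1}]$, the substitution $x_j\mapsto{\bf f}$ is a continuous automorphism of $B[[x_1,\ldots,x_m]]$. It carries $dx_j$ to $d{\bf f}$. Dualizing, we obtain two facts:
\begin{enumerate}
\item $H_i[a_j^{-1}]=0$ for $i\geq2$.
\item An element of $H_1[a_j^{-1}]$ vanishes if it pairs to zero with all the forms $d({\bf f}^k)$.
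\end{enumerate}
By the second fact, the class of $\Phi$ lies in
$$
T:={\rm Ker}\Bigl(H_1\lra\bigoplus_{j=1}^mH_1[a_j^{-1}]\Bigr).
$$

{\it Step 2: one has $T=0$.}
The reason is that the locus $a_1=\ldots=a_m=0$ has codimension $m$, while $C_\bullet$ has length $m-1$. Place $A\otimes Z_i$ in cohomological degree $-i$. Consider the complex of flat modules
$$
\check C:=\bigotimes_{j=1}^m\bigl(A\lra A[a_j^{-1}]\bigr),
$$
with tensor products over $A$, in degrees $[0,m]$. The $a_j$ are distinct variables of the polynomial ring $A$. So $\check C$ has cohomology only in degree $m$. It follows that $\check C\otimes_AC_\bullet$ has cohomology only in the degrees $m-i$ with $1\leq i\leq m$, which are non-negative.

Let $C'=\tau_{\leq-2}C_\bullet$. By the first fact $\check C\otimes_AC'$ is quasi-isomorphic to $C'$, so it has no cohomology in degree $0$. The triangle $C'\to C_\bullet\to H_1[1]$ gives an exact sequence
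$$
0=H^{-1}(\check C\otimes_AC_\bullet)\lra H^0(\check C\otimes_AH_1)\lra H^0(\check C\otimes_AC')=0 .
$$
Its middle term is $T$.
\end{proof}

\section{The depth theorem}\label{S5}

\subsection{Classical polylogarithms}

Write $u=\log z\in V$. Up to a sign convention which plays no role,
\begin{equation}\label{dLi}
\delta\,\Li_n(z)=u\wedge\Li_{n-1}(z),\qquad\Li_1(z)=-\log(1-z).
\end{equation}

\begin{proposition}\label{Pone}
If $n\geq2$ and $\gamma\in\g_n$ vanishes on all $\Li_n(z)$, then $\gamma\in[\g',\g']$.
\end{proposition}

\begin{proof}
The adjoint action makes $\g'/[\g',\g']$ a module over $S(X)$. It is generated by $[X,X]$ and the $p_j$ with $j\geq2$. Let
$$
\kappa:S(X)\otimes\Lambda^2X\lra\g'/[\g',\g']
$$
be the module map extending the bracket. By the Jacobi identity it kills the Koszul boundaries coming from $S(X)\otimes\Lambda^3X$. The Koszul complex is exact, so $\kappa$ kills ${\rm Ker}\,\partial$. By Lemma \ref{Lper} it also kills $S(X)\otimes(J+\overline J)$. Write
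\begin{equation}\label{nf}
\gamma\equiv\sum_{j=2}^nQ_j\cdot p_j+\kappa(\Psi),\qquad Q_j\in S^{n-j}X,\quad\Psi\in S^{n-2}X\otimes\Lambda^2X,
\end{equation}
and decompose
$$
\partial\Psi=Q_1\otimes p_1+\Phi'+\Phi'',\qquad\Phi'\in S^{n-1}X\otimes P^\vee,\quad\Phi''\in S^{n-1}X\otimes\overline P{}^\vee .
$$
View elements of $S(X)$ as polynomial functions of $u$. By (\ref{dLi}), the assumption reads
\begin{equation}\label{id}
\sum_{j=1}^nQ_j(u)\,p_j(\Li_j(z))+\Phi'(u;\Li_1(z))+\Phi''(u;\Li_1(z))=0 .
\end{equation}

Fix $f\in P$, and take $z=ce^f$ with $c\neq0$ small. Then a polynomial function of $u$ is a polynomial in $\ell=\log|c|$ and in the coefficients of $f$ and $\overline f$. We have $\Li_1(z)=\sum_{k\geq1}c^ke^{kf}/k$. For $k\geq1$, take the $k$-th Fourier coefficient of (\ref{id}) with respect to $\arg c$. The term with $\Phi''$ involves only powers of $\overline c$ and does not contribute. Using (\ref{sv}) we get
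\begin{equation}\label{Laurent}
\sum_{j=1}^n\alpha_j\,Q_j(\ell,f,\overline f)\sum_{r=0}^{j-1}\frac{2^rB_r}{r!}\,\ell^r\,k^{r-j}\;+\;\sum_{s\geq1}\frac{k^{s-1}}{s!}\,\Phi'(\ell,f,\overline f;f^s)=0,
\end{equation}
with constants $\alpha_j\neq0$. The last sum is finite, since $\Phi'$ involves finitely many Taylor coefficients and $f(0)=0$.

So the left side of (\ref{Laurent}) is a Laurent polynomial in $k$ vanishing at all positive integers. Hence all its coefficients vanish. They vanish for every $f$ and all sufficiently negative $\ell$, and therefore as polynomials in independent variables $\ell,f,\overline f$. The first sum contains only negative powers of $k$, and the second only non-negative ones. The coefficients of $k^{-n},\ldots,k^{-1}$ give successively $Q_n=\ldots=Q_1=0$. The other coefficients give $\Phi'(\ell,f,\overline f;f^s)=0$ for all $s\geq1$.

Expand $\Phi'$ in monomials in $\ell$ and $\overline f$, and apply Proposition \ref{Pkey} to each coefficient. We find $\Phi'\in\partial(S(X)\otimes J)$. In the same way the negative Fourier coefficients give $\Phi''\in\partial(S(X)\otimes\overline J)$. Thus $\Psi\in{\rm Ker}\,\partial+S(X)\otimes(J+\overline J)$, and the right side of (\ref{nf}) is zero.
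\end{proof}

\subsection{Arbitrary depth}

Let ${\rm coLie}_d(Y)$ be the quotient of $Y^{\otimes d}$ by the shuffle products. The iterated cobracket $\overline\delta^{[d-1]}:\overline\cL\to{\rm coLie}_d(\overline\cL)$ is the transpose of the formation of brackets of length $d$.

\begin{lemma}\label{Ldepth}
One has $\cD_d\subset\cC_d$. The space $\overline\delta^{[d-1]}(\cD_d)$ contains all the tensors
$$
\Li_{n_1}(z_1)\otimes\ldots\otimes\Li_{n_d}(z_d),\qquad n_i\geq2,\quad z_i\in\cO,\quad0<|z_i|<1 .
$$
\end{lemma}

\begin{proof}
We use two consequences of Goncharov's formula for the coproduct of iterated integrals \cite{G01}. The first says that $\overline\delta^{[d]}$ kills multiple polylogarithms of depth at most $d$ \cite[Proposition 4.1]{MR}. The second, from \cite[Section 3]{CGRR}, concerns the element $\Li_{n-d;1,\ldots,1}(z_1,\ldots,z_d)$. By the shuffle relations this is a combination of weight $n$ and depth $d$ multiple polylogarithms with the same arguments. One has
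\begin{equation}\label{iter}
\overline\delta^{[d-1]}\,\Li_{n-d;1,\ldots,1}(z_1,\ldots,z_d)=\sum_{n_1+\ldots+n_d=n,\ n_i\geq2}\Li_{n_1}(z_1)\otimes\ldots\otimes\Li_{n_d}(z_d).
\end{equation}
These identities hold for the framed Hodge-Tate structures at each point of $U$. They then hold in $\cL$ as well. Indeed, $\cH_n$ embeds into $V\otimes_\Q\cO^{\otimes_\Q(n-1)}$ by \cite[Section 4]{GZ}, so restriction to a very general point is injective on any countably generated Hopf subalgebra of $\cH$.

Now argue as in \cite{CGRR}. The function $z_i$ has $N_i$ roots of order $N_i$ in $\cO$, all of modulus less than one. Sum (\ref{iter}) over all choices of these roots. By the distribution relation
$$
\sum_{y^N=z}\Li_k(y)=N^{1-k}\,\Li_k(z),
$$
the term indexed by $(n_1,\ldots,n_d)$ gets multiplied by $\prod_iN_i^{1-n_i}$. These monomials are linearly independent functions of $(N_1,\ldots,N_d)$. So each term lies in the image separately.
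\end{proof}

Denote by $\Gamma_1=\g'$ and $\Gamma_{d+1}=[\g',\Gamma_d]$ the lower central series of $\g'$.

\begin{theorem}\label{TD}
The annihilator of $\cD_d$ in $\g'$ is $\Gamma_{d+1}$. The Lie algebra $\g'$ is free.
\end{theorem}

\begin{proof}
The space $\Gamma_{d+1}$ kills $\cC_d$, and hence $\cD_d$. By Proposition \ref{Pone}, the space $Y=\Gamma_1/\Gamma_2$ embeds into $\Hom_\Q(\cD_1,\C)$. Consequently a non-zero element of the degree $d$ part ${\rm Lie}_d(Y)\subset Y^{\otimes d}$ of the free Lie algebra pairs non-trivially with some tensor product of $d$ classical polylogarithms. By Lemma \ref{Ldepth}, the composition
$$
{\rm Lie}_d(Y)\lra\Gamma_d/\Gamma_{d+1}\lra\Hom_\Q(\cD_d,\C)
$$
is injective. The first arrow is onto. So it is bijective, and the second arrow is injective. The injectivity gives the first claim, by induction on $d$. The bijectivity shows that the positively graded Lie algebra $\g'$ is free.
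\end{proof}

\subsection{Proof of Theorem \ref{TB}}

The inclusion $\cD_d\subset\cC_d$ is part of Lemma \ref{Ldepth}. The functions $\Pi_{\bf j}$ map $\cL_n$ to the Fr\'echet space $\bigoplus_{\bf j}C(U^k,\R)$, where $k$ is the length of ${\bf j}$. There the closure of a $\Q$-subspace is a real subspace. By the Hahn-Banach theorem it suffices to treat functionals
$$
\gamma(w)=\sum_{\bf j}\int_{U^k}\Pi_{\bf j}(w)\,d\mu_{\bf j},
$$
where the $\mu_{\bf j}$ are signed measures with compact support. We must show that if $\gamma$ kills $\cD_d\cap\cL_n$, then it kills $\cC_d\cap\cL_n$.

For $0\leq\rho\leq1$, let $\rho^*$ be the pull-back of variations along $x\mapsto\rho x$. By Lemma \ref{Lper}, there are elements $\gamma_l\in\g_n$ such that
$$
\gamma(\rho^*w)=\sum_{l\geq0}\rho^l\,\gamma_l(w)\qquad\mbox{for all }w\in\cL_n\mbox{ and }0\leq\rho\leq1 .
$$
The space $\cD_d$ is stable under $\rho^*$. So every $\gamma_l$ kills it. By Theorem \ref{TD} each $\gamma_l$ lies in $\Gamma_{d+1}$, and therefore kills $\cC_d$. It remains to take $\rho=1$. \qed

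\section{Period morphism for mixed Tate Breuil-Kisin-Fargues modules}\label{S6}

\paragraph{Fargues' classification.}
Let ${\cal X}$ be the Fargues-Fontaine curve of $\C_p$, with its point $\infty$. Then ${\cal X}-\{\infty\}={\rm Spec}\,R_0$, and the sections of $\cO_{\cal X}(n)$ over this open set form the module $R_n=t^nR_0$. We use Fargues' theorem in its rigidified form \cite[Section 3]{An}. It identifies the Tannakian category of rigidified Breuil-Kisin-Fargues modules up to isogeny with the category of triples $(M,{\cal E},\beta)$, where:
\begin{itemize}
\item $M$ is a finite-dimensional $\Q_p$-vector space;
\item ${\cal E}=\bigoplus_\lambda{\cal E}_\lambda$ is a graded vector bundle on ${\cal X}$, with ${\cal E}_\lambda$ semistable of slope $\lambda$;
\item $\beta$ is an isomorphism from $M\otimes\cO_{\cal X}$ to ${\cal E}$ over ${\cal X}-\{\infty\}$.
\end{itemize}
The Tate object ${\rm A}(n)$ is $(\Q_pt^n,\cO_{\cal X}(n))$, with $\beta$ given by the inclusion $\Q_pt^n\subset R_n$. An object is {\it mixed Tate} if it has a finite increasing filtration $W_\bullet$, indexed by even integers, with $\gr^W_{-2n}$ a sum of copies of ${\rm A}(n)$.

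\paragraph{The period matrix.}
For a mixed Tate object, ${\cal E}=\bigoplus_nD_n\otimes\cO_{\cal X}(n)$ with $\Q_p$-vector spaces $D_n$. Moreover $W_{-2n}{\cal E}$ is the sum of the pieces of slope at least $n$, and $\gr^W_{-2n}M=D_nt^n$. In particular every morphism is strict for $W$. Choose a splitting $s$ of the filtration on $M$, and write
$$
\beta\bigl(s(vt^j)\bigr)=\sum_{i\geq j}g_{ij}(v)\,t^j,\qquad v\in D_j,\quad g_{ij}\in\Hom(D_j,D_i)\otimes R_{i-j},\quad g_{jj}={\rm Id}.
$$
The matrix $g$ has the following properties.
\begin{enumerate}
\item A change of $s$ multiplies $g$ on the right by a unipotent matrix whose $(i,j)$-entries lie in $\Q_pt^{i-j}$. Every such matrix comes from a change of $s$.
\item It is compatible with direct sums, with tensor products, and with morphisms respecting the splittings.
\item Every unipotent matrix with $(i,j)$-entries in $R_{i-j}$ occurs. Indeed, it defines an isomorphism $\beta$ over ${\rm Spec}\,R_0$.
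\end{enumerate}

\paragraph{Proof of Theorem \ref{TC}.}
For an object framed by a vector in $D_0$ and a covector on $D_n$, set
$$
{\cal P}:=\sum_{0=i_0<\ldots<i_k=n}(-1)^k\bigotimes_{l=k}^{1}\Bigl(g_{i_li_{l-1}}\,t^{1-(i_l-i_{l-1})}\otimes t^{\otimes(i_l-i_{l-1}-1)}\Bigr)\ \in{\cal A}^\varphi_n(R).
$$
Here the intermediate spaces $D_{i_l}$ are contracted, and the framings are inserted at the two ends. This is the formula of \cite[Section 5.2]{GZ}. It is shown in \cite[Sections 3.1--3.3 and 5.2]{GZ} that it is independent of the splitting, and defines a morphism of graded Hopf algebras on equivalence classes of framed objects. That proof uses only properties 1 and 2 of the period matrix, so it applies here.

Take $D_0=\ldots=D_n=\Q_p$, and let the only off-diagonal entries be $g_{n-i+1,n-i}=r_i\in R_1$. This object exists by property 3. Its image is $(-1)^n\,\overline r_1\otimes r_2\otimes\ldots\otimes r_n$. So ${\cal P}$ is onto.

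A morphism of connected graded coalgebras is injective as soon as it is injective on primitive elements. In weight $n$ these form the group $\Ext^1({\rm A}(0),{\rm A}(n))$, which is $R_n/\Q_pt^n$ by properties 1 and 3. The class of $r\in R_n$ goes to $-\overline{rt^{1-n}}\otimes t^{\otimes(n-1)}$. This vanishes only for $r\in\Q_pt^n$. Hence ${\cal P}$ is an isomorphism.

Finally, let $M$ be a crystalline mixed Tate Galois representation. In the corresponding triple, ${\cal E}$ is the bundle of the isocrystal ${\rm D}_{\rm crys}(M)$, graded by slopes, and $\beta$ is the crystalline comparison isomorphism. So $g$ is the matrix of the crystalline period operator of \cite[Section 5.2]{GZ}, and the two period morphisms agree. \qed

\begin{thebibliography}{CMRR}

\bibitem[An]{An} J. Ansch\"utz, {\it Breuil-Kisin-Fargues modules with complex multiplication}, arXiv:1707.08857.

\bibitem[BD]{BD} A. Beilinson, P. Deligne, {\it Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994), 97--121.

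\bibitem[BL]{BL} A. Beilinson, A. Levin, {\it The elliptic polylogarithm}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994), 123--190.

\bibitem[Ch]{Ch} S. Charlton, {\it Symmetries of weight 6 multiple polylogarithms and Goncharov's depth conjecture}, arXiv:2405.13853.

\bibitem[CGRR]{CGRR} S. Charlton, H. Gangl, D. Radchenko, D. Rudenko, {\it On the Goncharov depth conjecture and polylogarithms of depth two}, arXiv:2210.11938.

\bibitem[CMRR]{CMRR} S. Charlton, A. Matveiakin, D. Radchenko, D. Rudenko, {\it The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.

\bibitem[Ga]{Ga} H. Gangl, {\it Multiple polylogarithms in weight 4}, arXiv:1609.05557.

\bibitem[G95]{G95} A. Goncharov, {\it Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995), 197--318.

\bibitem[G01]{G01} A. Goncharov, {\it Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.

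\bibitem[G15]{G15} A. Goncharov, {\it Exponential complexes, period morphisms, and characteristic classes}, arXiv:1510.07270.

\bibitem[GR]{GR} A. Goncharov, D. Rudenko, {\it Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.

\bibitem[GZ]{GZ} A. Goncharov, G. Zhu, {\it The Galois group of the category of mixed Hodge-Tate structures}, arXiv:1705.08175.

\bibitem[Gr]{Gr} M. Green, {\it Griffiths' infinitesimal invariant and the Abel-Jacobi map}, J. Differential Geom. 29 (1989), 545--555.

\bibitem[MR]{MR} A. Matveiakin, D. Rudenko, {\it Cluster polylogarithms I: quadrangular polylogarithms}, arXiv:2208.01564.

\bibitem[No]{No} M. Nori, {\it Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993), 349--373.

\bibitem[PSu]{PSu} S. Papadima, A. Suciu, {\it Chen Lie algebras}, Int. Math. Res. Not. 2004, no. 21, 1057--1086.

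\bibitem[PSz]{PSz} C. Peskine, L. Szpiro, {\it Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.

\bibitem[Ru]{Ru} D. Rudenko, {\it On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J. Amer. Math. Soc. 36 (2023), 1003--1060.

\end{thebibliography}

\end{document}
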